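\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,stmaryrd}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dbrac}[1]{\llbracket #1 \rrbracket}
\newcommand{\fr}[1]{\langle #1 \rangle}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dia}{\mathbf{dg}}
\newcommand{\had}{\mathbf{hg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
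\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{The diagonal grade equals the nilpotence index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diagonal grade of a power series is the least $n$ for which it is the diagonal of a rational function in $n+1$ variables. Harder and Kramer-Miller bounded this number from below by the nilpotence index of the local monodromy at the origin. We prove that their bound is an equality for every diagonal that is not a rational function. This settles a conjecture of Hassani, Maillard and Zenine, and shows that a diagonal is algebraic exactly when its minimal differential equation has no logarithmic solutions at the origin. The method also produces new diagonals. We prove Christol's conjecture for all nonresonant hypergeometric series of height two, including Christol's test case ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1\mid x)$. Finally, we show unconditionally that there is a series of diagonal grade $2$ and infinite Hadamard grade.
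\end{abstract}

\section{Introduction}

Let $K\subset\C$ be a number field. For a power series $h=\sum a_{i_0,\dots,i_n}x_0^{i_0}\cdots x_n^{i_n}$ put
\[
\Delta_n(h)=\sum_{i\ge0}a_{i,\dots,i}\,x^i .
\]
A series $f\in K\dbrac{x}$ is called a \emph{diagonal} if $f=\Delta_n(P/Q)$ for some $n$ and some $P,Q\in K[x_0,\dots,x_n]$ with $Q(0)\ne0$. A diagonal satisfies a Fuchsian differential equation. It is also \emph{globally bounded}: it converges near $0$, and $af(bx)$ has algebraic integer coefficients for some positive integers $a,b$. Christol conjectured that every globally bounded $D$-finite series is a diagonal \cite{Chr87,Chr90}. This paper compares the following two invariants.

\begin{definition}
The \emph{diagonal grade} $\dia(f)$ is the least $n$ for which $f=\Delta_n(P/Q)$ as above, and is $\infty$ if $f$ is not a diagonal. If $f\neq0$ is $D$-finite and its minimal differential operator $L_f$ is Fuchsian, the \emph{nilpotence index} $\Nil(f)$ is the size of the largest Jordan block of the monodromy of $L_f$ around $0$. Thus $\Nil(f)-1$ is the highest power of $\log x$ in the local solutions of $L_f$.
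\end{definition}

The series of grade $0$ are the rational functions, and those of grade at most $1$ are the algebraic functions \cite{Fur67}. The main theorem of Harder and Kramer-Miller \cite[Theorem 2.5, Corollary 2.6]{HKM} says that $\dia(f)\ge\Nil(f)$ for every diagonal $f\notin K(x)$. This determines $\dia(f)$ whenever a representation with few enough variables happens to be known. Hassani, Maillard and Zenine \cite{HMZ} had conjectured, on the basis of many examples, that the least number of variables exceeds the highest power of the logarithm by exactly two. The existence of such a representation is the half of their conjecture left open in \cite[Remark 2.7]{HKM}. We prove it, with no irreducibility or self-duality assumption on $L_f$ (Theorem~\ref{t:main}):
\[
\dia(f)=\Nil(f)\qquad\text{for every diagonal } f\notin K(x).
\]
In particular, a diagonal with no logarithms at the origin is algebraic (Corollary~\ref{c:algebraic}). This had been predicted by conjectures of Christol and Andr\'e; see \cite[Conjecture 1.12]{BCR} and \cite[Conjecture 10]{BSS}.

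The proof also applies to series not previously known to be diagonals. The standard test case for Christol's conjecture, proposed by Christol himself, is
\[
{}_3F_2\left(\tfrac19,\tfrac49,\tfrac59;\tfrac13,1\mid x\right).
\]
Abdelaziz, Koutschan and Maillard \cite{AKM} and Bostan and Yurkevich \cite{BY} settled families of similar examples by explicit identities, but this one remained open (see \cite{BCR}). We show that it is the diagonal of a rational function in three variables. So is every globally bounded nonresonant hypergeometric series of height two, of any order (Theorem~\ref{t:height two}). Christol's conjecture follows for all nonresonant ${}_3F_2$. Our arguments do not give explicit rational functions, and they leave Christol's conjecture open in general.

A second measure of complexity, due to Allouche and Mend\`es France \cite{AMF}, uses the Hadamard product $\sum a_kx^k*\sum b_kx^k=\sum a_kb_kx^k$.

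\begin{definition}
For a series $f$ that is not rational, the \emph{Hadamard grade} $\had(f)$ is the least number of algebraic series with Hadamard product $f$, and is $\infty$ if there is no such factorization.
\end{definition}

One has $\dia(f)\le\had(f)$ by \cite[Lemma 3.2]{HKM}, so one may ask whether $\had(f)$ also equals $\Nil(f)$. Rivoal and Roques \cite{RR} deduced from the Lang--Rohrlich conjecture that ${}_3F_2(\frac17,\frac27,\frac47;\frac12,1\mid x)$ has infinite Hadamard grade. As observed in \cite[Remark 4.2]{HKM}, that conjecture and Christol's would together give a diagonal of infinite Hadamard grade. We remove both hypotheses: this series has $\dia=2$ and $\had=\infty$ (Corollary~\ref{c:infinite}).

The equality $\dia=\Nil$ is proved in \S\ref{s:monodromy}. There we describe diagonals as periods over cycles of lowest weight in a limit mixed Hodge structure. When the nilpotence index is small, semisimplicity of monodromy lets us move such a cycle to the boundary, which lowers the dimension by one. In \S\ref{s:applications} we combine this description with Fedorov's formula for hypergeometric Hodge numbers. Hadamard grades are treated in \S\ref{s:hadamard}, where the main tool is a theorem of van der Put and Singer on reciprocals of $P$-recursive sequences.

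\section{Local monodromy and the diagonal grade}\label{s:monodromy}

\subsection{Background on limit mixed Hodge structures and periods}

Varieties may be reducible or empty. A variety $Z$ over $\C(x)$ spreads out to a family over a dense Zariski open set $S\subset\A^1\smallsetminus\{0\}$, which we shrink whenever convenient. The homology and cohomology groups of the fibers, with complex coefficients, then form local systems $H_i(Z)$, $H^i(Z)$, $H^i_c(Z)$ on $S$, all defined over $\Q$. We identify a local system with its space of sections over a short interval $(0,\epsilon)$, on which $\pi_1(S)$ acts. Let $T$ be the monodromy around $0$ and let $N$ be the logarithm of its unipotent part. Morphisms of local systems commute with $N$. We use the following standard facts.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} Each of these local systems is an admissible variation of mixed Hodge structure, and so carries a limit mixed Hodge structure at $0$ \cite{SZ,Sai}. Its weight filtration $M_\bullet$ satisfies $NM_k\subset M_{k-2}$. Poincar\'e duality, and the maps in the long exact sequence for $H^*_c$ of a closed subvariety and its complement, are morphisms of limit mixed Hodge structures. In particular they are strict for $M_\bullet$.

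\item\label{H2} The limit Hodge filtration has the same graded dimensions as the Hodge filtration of a fiber. Hence, if all Hodge types $(p,q)$ of the fibers satisfy $a\le p\le b$, then by Hodge symmetry the weights of the limit lie in $[2a,2b]$. For $H^i(Z)$ one can take $a=\max(0,i-\dim Z)$ and $b=i$ \cite[8.2.4]{Del74}.

\item\label{H3} If $X$ is smooth and projective, then $H^d(X)$ is a semisimple local system \cite[4.2.6]{Del71}, and $N^d\colon \mathrm{Gr}^M_{2d}H^d(X)\to\mathrm{Gr}^M_0H^d(X)$ is bijective \cite[6.16]{Sch}. With \ref{H2} this gives $M_0H^d(X)=N^dH^d(X)$.
\end{enumerate}

Let $U$ be smooth and affine of pure dimension $d$ over $\C(x)$. Using Poincar\'e duality $H_d(U)\cong H^d_c(U)(d)$, we set
\[
\Lambda(U)=M_{-2d}H_d(U)=M_0H^d_c(U).
\]
By \ref{H2} the limit weights of $H_d(U)$ lie in $[-2d,0]$. Therefore
\begin{equation}\label{e:image}
N^dH_d(U)\subset\Lambda(U)\qquad\text{and}\qquad N^{d+1}H_d(U)=0.
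\end{equation}

\begin{definition}
A \emph{period map} on a local system $V$ is a linear map $\lambda$, commuting with the action of $\pi_1(S)$, from $V$ to the space of multivalued holomorphic functions on $S$ that have moderate growth at each point of $\mathbb P^1\smallsetminus S$. We let $\cP_d$ be the set of convergent series $f\in\C\dbrac{x}$ of the form $f=\lambda(\gamma)$, where $U$ is smooth and affine of pure dimension $d$ over $\C(x)$, $\lambda$ is a period map on $H_d(U)$, and $\gamma\in\Lambda(U)$.
\end{definition}

The composite of a morphism of local systems and a period map is a period map. We also have:

\begin{enumerate}[label=(H\arabic*),start=4]
\item\label{H4} Every period map on $H_d(U)$ has the form $\gamma\mapsto\int_\gamma\omega$ with $\omega\in\Gamma(U,\Omega^d_{U/\C(x)})$.
\end{enumerate}

Indeed, a period map is a holomorphic section of the Gauss--Manin bundle whose coordinates in a flat frame have moderate growth. The Gauss--Manin connection is regular, so this section is algebraic \cite[II, \S\S4--7]{Del70}. It is represented by a global $d$-form because $U$ is affine.

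\subsection{Vanishing tori}

The interpretation of diagonals as integrals over vanishing tori is due to Deligne \cite{Del84} and Christol \cite{Chr85}. For smooth proper families, Andr\'e \cite[Chapter IX]{And} used such integrals to study periods over cycles in the image of the top power of $N$. We need a version for open varieties.

Let $U$ be as above. A \emph{model} of $U$ is a proper flat map $\pi\colon\cX\to B$, where $B\subset\A^1$ is a Zariski neighborhood of $0$ and $\cX$ is smooth, together with a simple normal crossings divisor $\cE$ containing $Y=\pi^{-1}(0)$, such that $\cU=\cX\smallsetminus\cE$ has generic fiber $U$. Models exist by the theorems of Nagata and Hironaka. The fiber $Y$ need not be reduced.

Suppose that $p\in Y$ lies on exactly $r$ components of $\cE$. On an \'etale neighborhood of $p$ there are coordinates $z_0,\dots,z_d$ centered at $p$ with
\begin{equation}\label{e:monomial}
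\cE=\{z_0\cdots z_{r-1}=0\},\qquad \pi=z^m=z_0^{m_0}\cdots z_{r-1}^{m_{r-1}},
\end{equation}
where the $m_i\ge0$ are not all zero. (A unit factor in $\pi$ is absorbed by extracting a root.) For small $x\neq 0$, let $F_p$ be the intersection of the fiber $\cU_x$ with a small polydisc around $p$. In polar coordinates, $F_p$ is the product of a convex set and a disjoint union of $\gcd(m_i)$ real tori of dimension $r-1$.

We call $p$ a \emph{corner} if $r=d+1$. In that case $F_p$ retracts onto
\[
\Gamma_p=\{z: z^m=x,\ |z_i|=\rho_i\text{ for all }i\},
\]
where the $\rho_i$ are small radii with $\rho^m=|x|$. This is a fiber of the map $z^m$ from the torus $\{|z_i|=\rho_i\}$ to a circle, and we orient it accordingly. We call the connected components of $\Gamma_p$ \emph{vanishing tori}. They are permuted cyclically by $T$.

The next lemma is a form of the familiar description of the extreme weight of a limit by the deepest strata of a model (compare \cite{SZ}).

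\begin{lemma}\label{l:tori}
For any model of $U$, the vanishing tori span $\Lambda(U)$.
\end{lemma}

\begin{proof}
We use mixed Hodge modules \cite{Sai}. Let $j\colon\cU\to\cX$ be the inclusion and let $\Psi=\psi_\pi Rj_*\Q$ be the complex of nearby cycles on $Y$, with no perverse shift. Nearby cycles commute with proper direct images \cite[2.14]{Sai}, so $H^q(Y,\Psi)$ is $H^q(U)$ with its limit mixed Hodge structure. The stalk cohomology at $p$ is $H^q(\Psi_p)=H^q(F_p)$.

We claim that $H^q(\Psi_p)$ is pure of weight $2q$. The claim is \'etale local. We may therefore assume that $\cU=\mathbb G_m^r\times\A^{d+1-r}$, that $\pi$ is a proper extension of the monomial map \eqref{e:monomial} on $\A^{d+1}$, and that $p$ is the origin. Polar coordinates show that $F_p\subset\cU_x$ is now a homotopy equivalence. Hence the morphism of mixed Hodge structures $H^q(Y,\Psi)\to H^q(\Psi_p)$ is an isomorphism. Each $\cU_x$ is a disjoint union of copies of $\mathbb G_m^{r-1}\times\A^{d+1-r}$, so $H^q(\cU_x)$ is of type $(q,q)$. The claim follows from \ref{H2}.

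Return to the given model, and let $\Sigma$ be its finite set of corners. If $p\notin\Sigma$, then $H^q(\Psi_p)=0$ for $q\ge d$, and for $q\le d-1$ this group has weight $2q\le q+(d-1)$. An upper bound on the weights of a complex can be checked on stalks, and it is preserved by direct images with compact support \cite[\S\S4.5--4.6]{Sai}. So $\Psi|_{Y\smallsetminus\Sigma}$ has weights at most $d-1$, and $H^d_c(Y\smallsetminus\Sigma,\Psi)$ has weights at most $2d-1$. In the exact sequence
\[
H^d_c(Y\smallsetminus\Sigma,\Psi)\longrightarrow H^d(U)\longrightarrow\bigoplus_{p\in\Sigma}H^d(F_p)
\]
the last term is pure of weight $2d$. The kernel of the second map is therefore exactly $M_{2d-1}H^d(U)$. Dually, the image of $\bigoplus_{p\in\Sigma}H_d(F_p)$ in $H_d(U)$ is $M_{-2d}H_d(U)$.
\end{proof}

We now compute the periods over these tori. Let $\omega\in\Gamma(U,\Omega^d_{U/\C(x)})$. After shrinking $B$ around $0$, the form $\frac{d\pi}{\pi}\wedge\omega$ is regular on $\cU$. At a corner $p$ we can write
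\[
\frac{d\pi}{\pi}\wedge\omega=g(z)\,\frac{dz_0}{z_0}\wedge\dots\wedge\frac{dz_d}{z_d},\qquad g=\sum_{a\in\Z^{d+1}}g_az^a,
\]
where $g$ is an algebraic power series divided by a monomial. Since $T\Gamma_p=\Gamma_p$, the function $\int_{\Gamma_p}\omega$ is single-valued on a punctured disc. By Fubini's theorem its $k$-th Laurent coefficient is $\frac1{2\pi i}$ times the integral of $z^{-km}\frac{d\pi}{\pi}\wedge\omega$ over $\{|z_i|=\rho_i\}$. Thus
\begin{equation}\label{e:period}
\int_{\Gamma_p}\omega=(2\pi i)^d\sum_{k\in\Z}g_{km}\,x^k .
\end{equation}

To return to rational functions we use a construction of Denef and Lipshitz \cite[Theorem 6.2]{DL}, in the form given in \cite[Lemma 3.2]{HKM}. We include the proof because we also need to descend from $\C$ to $K$.

\begin{lemma}\label{l:rational}
If $G\in\C\dbrac{y_0,\dots,y_d}$ is algebraic and $f=\Delta_d(G)$ lies in $K\dbrac{x}$, then $\dia(f)\le d+1$.
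\end{lemma}

\begin{proof}
The algebraic power series form the henselization of $\C[y]_{(y)}$. By the local structure of \'etale maps, $G=W(y,\phi(y))$, where $W(y,u)$ is rational and regular at the origin, $\phi(0)=0$, and $P(y,\phi(y))=0$ for a polynomial $P(y,u)$ with $P_u(0,0)\ne0$. The polynomial $P(uy,u)/u$ does not vanish at the origin, so
\[
R(y,u)=u\,W(uy,u)\frac{P_u(uy,u)}{P(uy,u)}=\sum R_{a,l}\,y^au^l
\]
is regular there. For small $\epsilon$ and $|y|\ll\epsilon$, the residue theorem gives $G(y)=\frac1{2\pi i}\oint_{|u|=\epsilon}R(y/u,u)\frac{du}u$. So the coefficient of $y^a$ in $G$ is $R_{a,\,a_0+\dots+a_d}$. Define a rational function $h$, regular at the origin, by
\[
h(y,u^{d+1})=\frac1{d+1}\sum_{\zeta^{d+1}=1}R(y,\zeta u).
\]
Then $\Delta_{d+1}(h)=f$.

Write $h$ as a quotient of polynomials whose denominator has constant term $1$. Their coefficients generate a $K$-algebra of finite type, which contains all Taylor coefficients of $h$. By the Nullstellensatz this algebra has a $K$-homomorphism to a finite Galois extension of $K$. Apply this homomorphism to $h$ and average over the Galois group. The result is a rational function over $K$, regular at the origin, with diagonal $f$.
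\end{proof}

\begin{proposition}\label{p:periods}
Let $f\in K\dbrac{x}$.
\begin{enumerate}[label=(\roman*)]
\item If $f=\Delta_n(h)$ with $h$ rational and regular at the origin, then $f\in\cP_n$.
\item If $f\in\cP_d$, then $\dia(f)\le d+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $h=P/Q$ with $Q(0)\neq0$. Let $\pi=x_0\cdots x_n$ on $\mathcal W=\A^{n+1}\smallsetminus\{Q=0\}$, and let $U$ be the generic fiber of $\pi$. The divisor $\{\pi=0\}$ already has simple normal crossings on $\mathcal W$, so $U$ has a model containing $\mathcal W$ as an open set. The origin is a corner with $m=(1,\dots,1)$. For $\omega=h\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$ we have $g=h$, so \eqref{e:period} gives $f=(2\pi i)^{-n}\int_{\Gamma_0}\omega$. By Lemma~\ref{l:tori}, $\Gamma_0\in\Lambda(U)$.

(ii) By \ref{H4} we have $f=\int_\gamma\omega$ with $\gamma\in\Lambda(U)$. Choose a model. By Lemma~\ref{l:tori}, $\gamma$ is a linear combination of vanishing tori, and $T$ has finite order on $\Lambda(U)$. As $f$ is single-valued near $0$, we may replace $\gamma$ by its average under the powers of $T$. Then $\gamma$ is a linear combination of the cycles $\Gamma_p$. Since $f$ has no terms of negative degree, \eqref{e:period} shows that $f$ is a linear combination of series $\sum_{k\ge0}g_{km}x^k$, one for each corner. Such a series is the diagonal of
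\[
G(y)=\sum_{a\in\Z_{\ge0}^{d+1}}g_{(a_0m_0,\dots,a_dm_d)}\,y^a .
\]
By Lemma~\ref{l:rational}, it remains to check that $G$ is algebraic.

The coefficient of a fixed power of $z_i$ in an algebraic power series is algebraic, because it is obtained by differentiating and setting $z_i=0$. We may therefore discard the terms of $g$ with a negative exponent, one variable at a time. Next, for each $i$ with $m_i>0$, average over the substitutions $z_i\mapsto\zeta z_i$ with $\zeta^{m_i}=1$ and put $y_i=z_i^{m_i}$. For each $i$ with $m_i=0$, set $z_i=0$ and multiply by $(1-y_i)^{-1}$. These operations preserve algebraicity, and they produce $G$.
\end{proof}

\subsection{Main results}

The following descent is the central step.

\begin{proposition}\label{p:descent}
Let $d\ge1$ and let $f\in\cP_d$ be nonzero. If $\Nil(f)\le d$, then $f\in\cP_{d-1}$.
\end{proposition}

\begin{proof}
Write $f=\lambda(\gamma)$, where $\lambda$ is a period map on $H^d_c(U)$ and $\gamma\in M_0H^d_c(U)$. Let $X$ be a smooth projective variety over $\C(x)$ containing $U$ as a dense open set, and put $D=X\smallsetminus U$. There is an exact sequence
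\[
H^{d-1}(D)\xrightarrow{\ \partial\ }H^d_c(U)\xrightarrow{\ \iota\ }H^d(X).
\]

We first move $\gamma$ into $\ker\iota$ without changing its period. Let $V\subset H^d_c(U)$ be the complex local system spanned by the $\pi_1(S)$-orbit of $\gamma$. By \ref{H3}, $\iota(\gamma)\in M_0H^d(X)=N^dH^d(X)$, and $\iota(V)$ is a direct summand of the local system $H^d(X)$. The projection onto this summand commutes with $N$, so $\iota(\gamma)\in N^d\iota(V)$. Choose $\delta\in V$ with $\iota(\gamma)=\iota(N^d\delta)$, and put
\[
\gamma'=\gamma-N^d\delta .
\]
Then $\iota(\gamma')=0$, and $\gamma'\in M_0H^d_c(U)$ by \eqref{e:image}. The space $\lambda(V)$ is spanned by analytic continuations of $f$, so it lies in the solution space $\Sol(L_f)$. By hypothesis $N^d$ vanishes on $\Sol(L_f)$. Hence $\lambda(N^d\delta)=N^d\lambda(\delta)=0$, and $\lambda(\gamma')=f$.

By strictness, $\gamma'=\partial\gamma''$ for some $\gamma''\in M_0H^{d-1}(D)$. Choose a smooth affine open set $U'\subset D$ of pure dimension $d-1$ whose complement $Z$ has dimension at most $d-2$; if $d=1$ then $Z$ is empty. Consider the exact sequence
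\[
H^{d-1}_c(U')\xrightarrow{\ \kappa\ }H^{d-1}(D)\longrightarrow H^{d-1}(Z).
\]
Since $d-1-\dim Z\ge1$, we have $M_0H^{d-1}(Z)=0$ by \ref{H2}. So $\gamma''$ lies in the image of $\kappa$. By strictness again, $\gamma''=\kappa(\gamma''')$ with $\gamma'''\in M_0H^{d-1}_c(U')=\Lambda(U')$. The period map $\lambda\circ\partial\circ\kappa$ sends $\gamma'''$ to $f$.
\end{proof}

\begin{theorem}\label{t:main}
Let $f\in K\dbrac{x}$ be a diagonal that is not a rational function. Then
\[
\dia(f)=\Nil(f).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{p:periods}(i) there is a least $d\ge0$ with $f\in\cP_d$. We have $\Nil(f)\ge d+1$: this is trivial if $d=0$, and it follows from Proposition~\ref{p:descent} and the minimality of $d$ otherwise. Proposition~\ref{p:periods}(ii) now gives $\dia(f)\le d+1\le\Nil(f)$. The opposite inequality is \cite[Corollary 2.6]{HKM}.
\end{proof}

\begin{remark}
The same argument recovers the inequality of Harder and Kramer-Miller. If $n\ge1$, the variety $U$ in the proof of Proposition~\ref{p:periods}(i) is open in $X=\mathbb P^n$, and $M_0H^n(\mathbb P^n)=0$. So the proof of Proposition~\ref{p:descent} works with $\delta=0$ and gives $f\in\cP_{n-1}$. Since $L_f$ is minimal and Fuchsian, the continuations of $f$ span $\Sol(L_f)$. Then \eqref{e:image} gives $\Nil(f)\le n$. Rational functions must be excluded from the theorem, because they have $\dia=0$ and $\Nil=1$.
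\end{remark}

\begin{corollary}\label{c:algebraic}
Let $f$ be a nonzero diagonal. Then $\dia(f)$ is at most the order of $L_f$. Moreover, $f$ is algebraic if and only if no solution of $L_f$ at $x=0$ involves a logarithm.
\end{corollary}

\begin{proof}
Both statements are clear for rational $f$. Otherwise apply Theorem~\ref{t:main}, noting that $\Nil(f)$ is at most the order of $L_f$, and that $\dia(f)\le1$ exactly when $f$ is algebraic.
\end{proof}

\section{Applications}\label{s:applications}

Proposition~\ref{p:periods}(ii) does not assume that $f$ is a diagonal. We use it here to prove new cases of Christol's conjecture.

\subsection{Hypergeometric functions}

\paragraph{Notation and known results}
Let $\alpha,\beta\in\Q^n$, with $\beta_n=1$ and no $\beta_j\in\Z_{\le0}$. We always assume that the parameters are \emph{nonresonant}, that is, $\alpha_i-\beta_j\notin\Z$ for all $i,j$. In particular no $\alpha_i$ is an integer. With $\theta=x\frac d{dx}$, the series
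\[
F={}_nF_{n-1}(\alpha;\beta\mid x)=\sum_{k\ge0}\frac{(\alpha_1)_k\cdots(\alpha_n)_k}{(\beta_1)_k\cdots(\beta_n)_k}x^k
\]
is annihilated by the Fuchsian operator
\begin{equation}\label{e:operator}
L(\alpha;\beta)=\prod_{j=1}^n(\theta+\beta_j-1)-x\prod_{i=1}^n(\theta+\alpha_i).
\end{equation}
In examples we omit $\beta_n$ from the notation, as is customary. The \emph{height} of $F$ is $\eta=\#\{j:\beta_j\in\Z\}$. Let $V(\alpha;\beta)$ be the local system of solutions of \eqref{e:operator} on $\mathbb P^1\smallsetminus\{0,1,\infty\}$.

For $s\in\Q/\Z$ let $\fr s$ be its representative in $(0,1]$. The group $\widehat\Z^\times$ acts on $\Q/\Z$. For $c\in\widehat\Z^\times$ and $0<y<1$ put
\[
\xi_c(y)=\#\{i:\fr{c\alpha_i}\le y\}-\#\{j:\fr{c\beta_j}\le y\}.
\]
We need four results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Levelt; see \cite[Propositions 3.2, 3.3, Theorem 3.5]{BH}.) The local system $V(\alpha;\beta)$ is irreducible. In a suitable basis, the monodromy at $\infty$ and $T^{-1}$ are the companion matrices of $\prod_i(t-e^{2\pi\sqrt{-1}\alpha_i})$ and $\prod_j(t-e^{2\pi\sqrt{-1}\beta_j})$. In particular, $V(\alpha;\beta)$ depends only on the parameters modulo $\Z$, and $T$ has one Jordan block for each eigenvalue. This holds for nonresonant complex parameters as well.

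\item\label{F2} (Beukers--Heckman \cite[Theorem 4.8]{BH}.) The monodromy is finite if and only if, for every $c$, the points $c\alpha_i$ and $c\beta_j$ interlace on the circle $\R/\Z$.

\item\label{F3} (Christol \cite{Chr87}.) The series $F$ is globally bounded if and only if $\xi_c\ge0$ for every $c$.

\item\label{F4} (Fedorov \cite[Theorem 1]{Fed}.) Let $a_1\le\dots\le a_n$ be the numbers $\fr{c\alpha_i}$, and put
\[
\rho_c(i)=i-1-\#\{j:\fr{c\beta_j}<a_i\}.
\]
Then $V(c\alpha;c\beta)$ underlies a polarizable complex variation of Hodge structure whose Hodge numbers are $\#\rho_c^{-1}(p)$, up to shifting and reversing the index $p$. (Fedorov's two lists of parameters are our $1-\fr{c\beta_j}$ and $1-\fr{c\alpha_i}$.)
\end{enumerate}

\begin{lemma}\label{l:zigzag}
Suppose that $F$ is globally bounded. Then $0\le\xi_c\le\eta$ and $0\le\rho_c\le\eta-1$ for all $c$, and $\Nil(F)=\eta$.
\end{lemma}

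\begin{proof}
We have $\fr{-s}=1-\fr s$ for $s\ne0$. All $n$ of the $\alpha_i$, and exactly $n-\eta$ of the $\beta_j$, are nonzero in $\Q/\Z$. Hence $\xi_c(y)+\xi_{-c}(1-y)=\eta$ for all but finitely many $y$. By \ref{F3} and right continuity, $0\le\xi_c\le\eta$. By nonresonance, $\xi_c(a_i-\epsilon)\le\rho_c(i)\le\xi_c(a_i)-1$ for small $\epsilon>0$, which gives the bounds on $\rho_c$.

By \ref{F1}, the operator \eqref{e:operator} is minimal for $F$, and the sizes of the Jordan blocks of $T$ are the multiplicities of the $\beta_j$ in $\Q/\Z$. The class $0$ has multiplicity $\eta$. Any other multiplicity is the size of a jump of $\xi_1$, so it is at most $\eta$.
\end{proof}

By \ref{F1}, $F$ is not rational. Theorem~\ref{t:main} therefore shows that $\dia(F)$ is either $\eta$ or $\infty$. So the lower bound by the height in \cite[Theorem 3.8]{HKM} is attained by every nonresonant hypergeometric diagonal.

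\paragraph{Height two}
In this case global boundedness forces the equation to come from a family of abelian varieties.

\begin{lemma}\label{l:abelian}
If $F$ is globally bounded of height $2$, then $V(\alpha;\beta)$ is a direct summand of $H_1(A)$ for an abelian variety $A$ over $\C(x)$.
\end{lemma}

\begin{proof}
Let $\ell\ge3$ be a common denominator of the parameters and let $\zeta=e^{2\pi i/\ell}$. The companion matrices in \ref{F1} define a local system $\mathbb V$ of free $\Z[\zeta]$-modules, and
\[
\mathbb V\otimes_\Z\C=\bigoplus_{c\in(\Z/\ell)^\times}V_c,\qquad V_c\cong V(c\alpha;c\beta).
\]
Here $V_c$ is the eigenspace on which $\zeta$ acts by $\zeta^c$, and complex conjugation exchanges $V_c$ and $V_{-c}$. Choose a set $\Phi$ containing one element of each pair $\{c,-c\}$.

By \ref{F4} and Lemma~\ref{l:zigzag}, each $V_c$ with $c\in\Phi$ carries a complex variation of Hodge structure concentrated in two consecutive indices and polarized by a flat hermitian form $Q_c$. Label the two pieces by the types $(-1,0)$ and $(0,-1)$, and give $V_{-c}$ the conjugate structure. This makes $\mathbb V\otimes\R$ a real variation of type $\{(-1,0),(0,-1)\}$. For $u,v\in\mathbb V\otimes\R$ with components $u_c,v_c\in V_c$, put $E_c(u,v)=\pm\operatorname{Im}Q_c(u_c,v_c)$. With the appropriate signs, $\sum_{c\in\Phi}t_cE_c$ is a polarization whenever all $t_c>0$.

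A $\zeta$-invariant bilinear form pairs $V_c$ only with $V_{-c}$, and by Schur's lemma a flat pairing between these two is unique up to a scalar. So the $E_c$ form a basis of the space of flat $\zeta$-invariant alternating forms on $\mathbb V\otimes\R$. This space is defined over $\Q$. Hence its open cone $\{t_c>0\}$ contains a rational form.

Thus $\mathbb V$ is a polarizable integral variation of type $\{(-1,0),(0,-1)\}$ on a smooth algebraic curve. Every such variation is the first homology of an abelian scheme \cite[4.4.3]{Del71}. We take $A$ to be its generic fiber.
\end{proof}

\begin{theorem}\label{t:height two}
Let $F$ be a globally bounded nonresonant hypergeometric series of height $2$ with rational parameters. Then $F$ is the diagonal of a rational function in three variables over $\Q$, and $\dia(F)=2$.
\end{theorem}

\begin{proof}
Take $A$ as in Lemma~\ref{l:abelian}. By Bertini's theorem over the infinite field $\C(x)$, there is a smooth curve $C\subset A$ cut out by successive smooth hyperplane sections. Let $U\subset C$ be a dense affine open set. The map $H_1(U)\to H_1(C)$ is onto, and so is $H_1(C)\to H_1(A)$, by the Lefschetz hyperplane theorem. We obtain a surjection of local systems
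\[
\lambda\colon H_1(U)\longrightarrow V(\alpha;\beta)=\Sol(L(\alpha;\beta)).
\]
It is a period map because $L(\alpha;\beta)$ is Fuchsian.

By \ref{F1}, the generalized $1$-eigenspace of $T$ on $V(\alpha;\beta)$ is a single Jordan block of size $2$. Since $TF=F$, we have $F=N\widetilde F$ for some solution $\widetilde F$. Choose $\delta\in H_1(U)$ with $\lambda(\delta)=\widetilde F$. Then $F=\lambda(N\delta)$, and $N\delta\in\Lambda(U)$ by \eqref{e:image}. So $F\in\cP_1$, and Proposition~\ref{p:periods}(ii) with $K=\Q$ gives $\dia(F)\le2$. Equality holds because $\Nil(F)=2$.
\end{proof}

\begin{corollary}\label{c:3F2}
Every globally bounded nonresonant ${}_3F_2$ with rational parameters is a diagonal, and its diagonal grade equals its height.
\end{corollary}

\begin{proof}
Height $2$ is Theorem~\ref{t:height two}. The other two heights are classical cases of Christol's conjecture. If $\eta=1$, Lemma~\ref{l:zigzag} gives interlacing for every $c$, so $F$ is algebraic by \ref{F2}. If $\eta=3$, each $F_i=\sum_k\frac{(\alpha_i)_k}{(\beta_i)_k}x^k$ is a constant multiple of a shifted tail of a binomial series, hence algebraic. Then $F=\Delta_2(F_1(y_0)F_2(y_1)F_3(y_2))$ is a diagonal by Lemma~\ref{l:rational}. The grade is given by Theorem~\ref{t:main} and Lemma~\ref{l:zigzag}.
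\end{proof}

\subsection{Two examples}

\begin{example}\label{e:christol}
Christol's series ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1\mid x)$ is nonresonant with $\beta=(\frac13,1,1)$, so it has height $2$. As $y$ runs through $(0,1)$, the successive values of $\xi_c(y)$ are $0,1,0,1,2$ if $c\equiv1\bmod3$, and $0,1,2,1,2$ if $c\equiv2\bmod3$. By \ref{F3} and Theorem~\ref{t:height two}, this series is the diagonal of a rational function in three variables.
\end{example}

\begin{example}\label{e:seven}
The series ${}_3F_2(\frac17,\frac27,\frac47;\frac12,1\mid x)$ is also nonresonant of height $2$. The successive values of $\xi_c$ are $0,1,2,1,2$ if $c$ is a square modulo $7$, and $0,1,0,1,2$ otherwise. So it too has diagonal grade $2$.
\end{example}

\section{Diagonals of infinite Hadamard grade}\label{s:hadamard}

We now show that Theorem~\ref{t:main} has no analogue for the Hadamard grade. In this section algebraic series may have arbitrary complex coefficients.

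\subsection{Hypergeometric sequences}

A sequence $a=(a_k)$ is \emph{$P$-recursive} if $\sum a_kx^k$ is $D$-finite. Such sequences are closed under termwise products. We call $a$ \emph{hypergeometric} if, for all large $k$, we have $a_k\ne0$ and
\begin{equation}\label{e:ratio}
\frac{a_{k+1}}{a_k}=\mu\,\frac{\prod_i(k+\alpha_i)}{\prod_j(k+\beta_j)}
\end{equation}
for fixed $\mu\in\C^\times$ and $\alpha_i,\beta_j\in\C$. In that case we put
\[
\dv(a)=\sum_j[\beta_j]-\sum_i[\alpha_i]\in\Z[\C/\Z].
\]
This divisor is additive under termwise products. For $D=\sum n_s[s]$ supported on $\Q/\Z$ and $c\in\widehat\Z^\times$, set $I_c(D)=\sum n_s\fr{cs}$. Up to normalization, this is the function that Koblitz and Ogus \cite{KO} attach to a product of gamma values. It replaces the gamma values themselves, which Rivoal and Roques \cite{RR} compare using the Lang--Rohrlich conjecture. The replacement is made possible by the following result.

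\begin{theorem}[van der Put--Singer {\cite[Chapter 4]{vdPS}}]\label{t:vdps}
Let $(a_k)$ be a sequence of nonzero complex numbers such that $(a_k)$ and $(1/a_k)$ are both $P$-recursive. Then there is an $m\ge1$ such that $(a_{mk+l})_k$ is hypergeometric for each $0\le l<m$.
\end{theorem}

\begin{lemma}\label{l:algebraic factor}
Let $a$ be a hypergeometric sequence such that $g=\sum a_kx^k$ is algebraic and $\dv(a)\ne0$. Then $\dv(a)$ is supported on $\Q/\Z$, its coefficient at $0$ is $1$, and there is a nonzero $s\in\Q/\Z$ with $I_c(\dv(a))=\fr{cs}$ for all $c$.
\end{lemma}

\begin{proof}
The radius of convergence of $g$ is positive and finite, so the two products in \eqref{e:ratio} have the same degree. After rescaling $x$ we may assume $\mu=1$. Removing pairs of parameters that are congruent modulo $\Z$, we get $Q(k)a_k=P(k)v_k$ for large $k$. Here $P,Q$ are nonzero polynomials, and $v$ is hypergeometric with $\dv(v)=\dv(a)$ and nonresonant parameters $\alpha,\beta\in\C^n$, $n\ge1$. The operator $L=L(\alpha;\beta)$ of \eqref{e:operator} sends $\sum v_kx^k$ to a polynomial.

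Let $\cR=\C(x)[\theta]$, and let $\bar g,\bar v$ be the classes of $g$ and $\sum v_kx^k$ in the $\cR$-module $\C((x))/\C(x)$. Then $L\bar v=0$ and $Q(\theta)\bar g=P(\theta)\bar v$. We claim that $P(\theta)\bar v\neq0$. Otherwise $P(k)v_k=\sum_\nu p_\nu(k)\nu^k$ for large $k$, a nonempty finite sum with nonzero polynomials $p_\nu$. The sequences $\nu^k$ are linearly independent over $\C(k)$. So the ratio of consecutive terms of $P(k)v_k$ equals $\nu p_\nu(k+1)/p_\nu(k)$ for each $\nu$ in the sum. This forces $\dv(v)=0$, a contradiction.

By \ref{F1} the module $\cR/\cR L$ is simple. Therefore
\[
\cR/\cR L\cong\cR\bar v=\cR P(\theta)\bar v\subset\cR\bar g ,
\]
so $\cR/\cR L$ is a subquotient of $\cR g\subset\C((x))$. Since $g$ is algebraic, $\cR g$ has finite differential Galois group and is semisimple. Hence $\cR/\cR L$ embeds in $\cR g$. In other words, $L$ has a nonzero algebraic solution in $\C((x))$. The lowest term of this solution shows that some $\beta_j$ is an integer. By irreducibility all solutions of $L$ are algebraic, so the monodromy is finite and all parameters are rational.

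By \ref{F2}, for each $c$ the parameters can be ordered so that
\[
0<\fr{c\alpha_1}<\fr{c\beta_1}<\dots<\fr{c\alpha_n}<\fr{c\beta_n}=1 .
\]
Thus the coefficient of $\dv(a)$ at $0$ is $1$, and $0<I_c(\dv(a))<1$. Finally, $I_c(\dv(a))\equiv cs\bmod\Z$ for $s=\sum\beta_j-\sum\alpha_i$.
\end{proof}

\subsection{An obstruction to finite Hadamard grade}

\begin{theorem}\label{t:obstruction}
Let $F={}_nF_{n-1}(\alpha;\beta\mid x)$ be nonresonant of height $\eta$, with rational parameters. If $\had(F)<\infty$, then there are nonzero $s_1,\dots,s_\eta\in\Q/\Z$ such that
\[
\sum_{j=1}^n\fr{c\beta_j}-\sum_{i=1}^n\fr{c\alpha_i}=\fr{cs_1}+\dots+\fr{cs_\eta}\qquad\text{for all }c\in\widehat\Z^\times .
\]
\end{theorem}

\begin{proof}
Write $F=\sum u_kx^k$ and $u_k=a^{(1)}_k\cdots a^{(r)}_k$, where each $a^{(i)}$ has an algebraic generating series. No $u_k$ vanishes, and $(1/u_k)$ is hypergeometric. So $1/a^{(i)}_k=u_k^{-1}\prod_{j\ne i}a_k^{(j)}$ is $P$-recursive. Apply Theorem~\ref{t:vdps} to each $a^{(i)}$, and let $m$ be a common multiple of the resulting moduli. Then every $b^{(i)}=(a^{(i)}_{mk})_k$ is hypergeometric. Its generating series is algebraic, as one sees by averaging over $m$-th roots of unity. With $u'=(u_{mk})_k$ we have
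\begin{equation}\label{e:divisors}
\dv(u')=\sum_{i=1}^r\dv(b^{(i)}).
\end{equation}

Multiplying $m$ consecutive ratios $u_{k+1}/u_k$ shows that $\dv(u')$ is obtained from $\dv(u)$ by replacing each $[s]$ with $\sum_{ms'=s}[s']$. Hence the coefficient of $\dv(u')$ at $0$ is $\eta$. Moreover $\sum_{ms'=s}\fr{cs'}=\fr{cs}+\frac{m-1}2$, and $\dv(u)$ has degree $0$, so $I_c(\dv(u'))=I_c(\dv(u))$.

By Lemma~\ref{l:algebraic factor}, comparing coefficients at $0$ shows that exactly $\eta$ terms on the right of \eqref{e:divisors} are nonzero. Applying $I_c$ to \eqref{e:divisors} and using the lemma again gives the result.
\end{proof}

\begin{corollary}\label{c:infinite}
The series $F={}_3F_2(\frac17,\frac27,\frac47;\frac12,1\mid x)$ has $\dia(F)=2$ and $\had(F)=\infty$. In particular, not every diagonal is a Hadamard product of algebraic series.
\end{corollary}

\begin{proof}
The diagonal grade was found in Example~\ref{e:seven}. Suppose that $\had(F)<\infty$, and let $\chi$ be the quadratic character modulo $7$. Theorem~\ref{t:obstruction} gives nonzero $s,s'\in\Q/\Z$ such that $\fr{cs}+\fr{cs'}$ equals $\frac32$ when $\chi(c)=1$ and $\frac12$ when $\chi(c)=-1$. Consequently
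\begin{equation}\label{e:arcs}
\fr{cs}\in(\tfrac12,1)\ \text{ if }\chi(c)=1,\qquad \fr{cs}\in(0,\tfrac12)\ \text{ if }\chi(c)=-1 .
\end{equation}
Write $s=y+z$, where $y$ has order $7^e$ and $z$ has order prime to $7$. Let $c$ range over the factor $\Z_7^\times$ of $\widehat\Z^\times$, so that $cs=cy+z$.

If $e=0$, then $cs$ does not depend on $c$, contrary to \eqref{e:arcs}. If $e\ge2$, the elements $c\equiv1\bmod7^{e-1}$ have $\chi(c)=1$ and give all seven points $s+j/7$. These do not lie in a half circle. If $e=1$, the points $cs$ are $z+j/7$ for $1\le j\le6$, and by \eqref{e:arcs} two of them lie in the same half circle exactly when their values $\chi(j)$ agree. The points with $j=2,3,4,5$ are in cyclic order and have $\chi(j)=1,-1,1,-1$. Four points in cyclic order cannot lie alternately in two disjoint arcs, so this case is impossible as well.
\end{proof}

\begin{thebibliography}{vdPS97}
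\small

\bibitem[AKM20]{AKM} Y.~Abdelaziz, C.~Koutschan and J.-M.~Maillard, On Christol's conjecture, \emph{J. Phys. A} 53 (2020); arXiv:1912.10259.

\bibitem[AMF11]{AMF} J.-P.~Allouche and M.~Mend\`es France, Hadamard grade of power series, \emph{J. Number Theory} 131 (2011).

\bibitem[And89]{And} Y.~Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem[BH89]{BH} F.~Beukers and G.~Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989).

\bibitem[BCR23]{BCR} A.~Bostan, X.~Caruso and J.~Roques, Algebraic solutions of linear differential equations: an arithmetic approach, arXiv:2304.05061.

\bibitem[BSS25]{BSS} A.~Bostan, B.~Salvy and M.~F.~Singer, On deciding transcendence of power series, arXiv:2504.16697.

\bibitem[BY22]{BY} A.~Bostan and S.~Yurkevich, On a class of hypergeometric diagonals, \emph{Proc. Amer. Math. Soc.} 150 (2022).

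\bibitem[Chr85]{Chr85} G.~Christol, Diagonales de fractions rationnelles et \'equations de Picard--Fuchs, \emph{Groupe d'\'etude d'analyse ultram\'etrique} 12 (1984/85).

\bibitem[Chr87]{Chr87} G.~Christol, Fonctions hyperg\'eom\'etriques born\'ees, \emph{Groupe d'\'etude d'analyse ultram\'etrique} 14 (1986/87).

\bibitem[Chr90]{Chr90} G.~Christol, Globally bounded solutions of differential equations, in \emph{Analytic number theory}, Lecture Notes in Math. 1434, Springer, 1990.

\bibitem[Del70]{Del70} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Del71]{Del71} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem[Del74]{Del74} P.~Deligne, Th\'eorie de Hodge III, \emph{Publ. Math. IH\'ES} 44 (1974).

\bibitem[Del84]{Del84} P.~Deligne, Int\'egration sur un cycle \'evanescent, \emph{Invent. Math.} 76 (1984).

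\bibitem[DL87]{DL} J.~Denef and L.~Lipshitz, Algebraic power series and diagonals, \emph{J. Number Theory} 26 (1987).

\bibitem[Fed18]{Fed} R.~Fedorov, Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles, \emph{Int. Math. Res. Not.} (2018); arXiv:1505.01704.

\bibitem[Fur67]{Fur67} H.~Furstenberg, Algebraic functions over finite fields, \emph{J. Algebra} 7 (1967).

\bibitem[HKM25]{HKM} A.~Harder and J.~Kramer-Miller, The diagonal and Hadamard grade of hypergeometric functions, arXiv:2504.10354.

\bibitem[HMZ25]{HMZ} S.~Hassani, J.-M.~Maillard and N.~Zenine, On the diagonals of rational functions: the minimal number of variables (unabridged version), arXiv:2502.05543.

\bibitem[KO79]{KO} N.~Koblitz and A.~Ogus, Algebraicity of some products of values of the $\Gamma$ function, appendix to P.~Deligne, Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales, \emph{Proc. Sympos. Pure Math.} 33, Part 2 (1979).

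\bibitem[RR14]{RR} T.~Rivoal and J.~Roques, Hadamard products of algebraic functions, \emph{J. Number Theory} 145 (2014).

\bibitem[Sai90]{Sai} M.~Saito, Mixed Hodge modules, \emph{Publ. Res. Inst. Math. Sci.} 26 (1990).

\bibitem[Sch73]{Sch} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973).

\bibitem[SZ85]{SZ} J.~Steenbrink and S.~Zucker, Variation of mixed Hodge structure I, \emph{Invent. Math.} 80 (1985).

\bibitem[vdPS97]{vdPS} M.~van der Put and M.~F.~Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.

\end{thebibliography}

\end{document}
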